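# Boundary flux of quasilinear diffusion on moving Lipschitz graphs: a non-linear Lewis–Murray theorem and its converse

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study positive solutions of $u_t=\operatorname{div}a(\nabla u)$ that vanish on a moving boundary, given by a graph that is Lipschitz in space and $\frac12$-Hölder in time. The flux law $a$ is only assumed to be strongly monotone and Lipschitz, so it need not be differentiable, homogeneous or a gradient. We determine when the flux through the boundary has a density. First, the density is positive exactly where a square function of the graph is finite, up to a null set. Second, a scale-invariant $L^q$ estimate holds for some $q>1$ if and only if the graph is regular in the sense of Lewis and Murray. Both criteria are independent of $a$ and were previously known for linear equations. Necessity follows by reducing the problem to a strongly monotone one on a half-space, and sufficiency follows from a decay estimate.

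## 1. Introduction

Diffusion in a region with a moving wall occurs in melting, filtration and the growth of deposits. The quantity of interest is often the flux through the wall. If the wall is rough, this flux is a priori only a measure, and it may be carried by a set of zero area. In addition, the flux law is frequently non-linear. One is thus led to ask which walls have a flux density, and whether the answer depends on the law.

We treat this question for
$$u_t=\operatorname{div}a(\nabla u)\quad\text{above the graph of }\phi(x,t),\qquad u=0\quad\text{on the graph},\tag{1.1}$$
where $\phi$ is of class Lip$(1,\frac12)$ and $a$ is strongly monotone and Lipschitz.

The linear case has a long history. Dahlberg [7] proved that harmonic measure on a Lipschitz graph has a density. Hunt conjectured the same for the heat equation on Lip$(1,\frac12)$ graphs, and Kaufman and Wu [16] disproved this. Lewis and Murray [19] showed that it suffices for $\phi$ to have half a time derivative in BMO; such graphs are called *regular*. The necessity of this condition was established about thirty years later by Bortz, Hofmann, Martell and Nyström [4]. Variable coefficients are treated in [3, 13]. Bortz, Egert, Ferris and Saari [2] recently obtained a qualitative criterion for the heat equation in terms of a square function.

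Less is known for non-linear laws. For the stationary $p$-Laplace equation, the analogue of Dahlberg's theorem follows from a Rellich identity [20]. For parabolic equations of linear growth in cylinders, Nyström, Persson and Sande [24] proved boundary Harnack inequalities and the doubling property of the flux measure. The evolutionary $p$-Laplace equation is studied in $C^{1,1}$ cylinders in [1], and square function estimates for it are given in [23]. To our knowledge, neither the theorem of Lewis and Murray nor its converse was known for (1.1) with non-linear $a$. The linear results do not apply. Although $u$ solves a linear equation with measurable coefficients, such equations can have singular flux even on a flat boundary [5].

We settle both directions. Let $\beta(z,r)$ be the normalized distance of $\phi$ from the affine functions of $x$, near $z=(x,t)$ and at scale $r$. Our first result, Theorem 7.1, states that for every positive solution and almost every $z$,
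$$\text{the flux density at }z\text{ is positive}\iff\int_0^1\beta(z,r)^2\,\frac{dr}r<\infty .$$
Our second result, Theorem 7.2, states that the flux satisfies a scale-invariant $L^q$ estimate for some $q>1$ if and only if $\phi$ is regular.

For necessity we use the level sets of a solution, as in [4]. The square function estimates of that paper rely on an integration by parts that is not available here. Instead, we observe that the hodograph transform [17] preserves monotonicity. We extend the transformed law to all gradients by means of Zarantonello's contraction [26]. The boundary is then the trace of a solution of a monotone Neumann problem on a half-space. We estimate this trace using Kaplan's test function [15] and translations, in the spirit of non-linear interpolation [25]. For sufficiency we prove a decay estimate modeled on the linear elliptic one of David, Li and Mayboroda [8], and we localize a computation of Fefferman, Kenig and Pipher [12].

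Section 2 presents the model problem, and Section 3 constructs a family of reference solutions. The hodograph formulation is given in Section 4. The two directions are analyzed in Sections 5 and 6 and combined in Section 7. Examples and conclusions follow in Sections 8 and 9.

## 2. Model problem

Let $n\ge1$. We write $X=(x,y)\in\mathbb R^{n-1}\times\mathbb R$ and $z=(x,t)\in\mathbb R^n$, and denote points of space-time by $(z,y)$. The operators $\nabla$ and $\operatorname{div}$ act on the spatial variables. Set
$$\|z\|=\max(|x|_\infty,|t|^{1/2}),\qquad Q(z,r)=\{z':\|z'-z\|<r\}.$$
For $\phi:\mathbb R^n\to\mathbb R$, let $\delta(z,y)=y-\phi(z)$, $\Omega=\{\delta>0\}$, $\Gamma=\{\delta=0\}$, and
$$T(z,r)=\{(z',y):z'\in Q(z,r),\ 0<\delta(z',y)<r\}.$$
Averages are denoted by $\operatorname{avg}$. For a function $\psi$ on $\mathbb R^n$, put $\psi_r(x,t)=r^{-n-1}\psi(x/r,t/r^2)$. We fix $\Phi\in C_c^\infty(Q(0,\frac12))$ that is non-negative and even in each variable, with $\int\Phi=1$ and $\Phi(0)>0$.

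### 2.1. Assumptions on the data and weak formulation

We assume:

**(A1)** The map $a:\mathbb R^n\to\mathbb R^n$ satisfies $a(0)=0$ and, for all $p,p'$,
$$(a(p)-a(p'))\cdot(p-p')\ge\Lambda^{-1}|p-p'|^2,\qquad |a(p)-a(p')|\le\Lambda|p-p'|.$$

**(A2)** For all $z,z'$, we have $|\phi(z)-\phi(z')|\le L\|z-z'\|$.

Constants $c,C>0$ and those implicit in $\approx$ depend only on $n,\Lambda,L$, unless stated otherwise.

**Remark 2.1 (On the assumptions).** The class of problems is invariant under translations and parabolic dilations. If $u$ is a solution, then $(u-p\cdot X)/b$, with $b>0$, is a solution for the law $(a(p+b\,\cdot)-a(p))/b$. This law satisfies (A1) with the same $\Lambda$. We use these normalizations freely.

**Definition 2.2 (Solutions and boundary flux).** A *solution* is a continuous weak solution of $u_t=\operatorname{div}a(\nabla u)$ with $\nabla u\in L^2_{\rm loc}$. It *vanishes on $\Gamma$* if it extends continuously by zero to the adjacent part of $\Gamma$.

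Let $u\ge0$ be such a solution in $T(z_0,r_0)$. Its extension by zero below $\Gamma$ is a subsolution. Hence there is a Radon measure $\mu_u\ge0$ on $Q(z_0,r_0)$, the *boundary flux*, such that
$$\iint_\Omega\big(u\Psi_t-a(\nabla u)\cdot\nabla\Psi\big)=\int\Psi(z,\phi(z))\,d\mu_u(z)\tag{2.1}$$
for all test functions $\Psi$ supported in $\{z\in Q(z_0,r_0),\ \delta<r_0\}$. We write $k_u$ for the density of its absolutely continuous part with respect to $dz$.

**Definition 2.3 (Regular graphs).** Let
$$\beta(z,r)^2=r^{-2}\inf_\ell\ \operatorname{avg}_{Q(z,r)}|\phi-\ell|^2,$$
where $\ell$ runs over the affine functions of $x$ alone. The function $\phi$ is *regular* if
$$\sup_{z_0,r_0}\ \operatorname{avg}_{z\in Q(z_0,r_0)}\int_0^{r_0}\beta(z,r)^2\,\frac{dr}r<\infty .$$

This is equivalent to the condition of Lewis and Murray; see [14] and [4, Section 2]. Note that $\beta\le L$. Moreover, $\beta(z,r)\le C_N\beta(z',r')$ whenever $Q(z,r)\subset Q(z',r')$ and $r'\le Nr$.

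### 2.2. Linear estimates

By a *linear solution* we mean a weak solution of $w_t=\operatorname{div}(B\nabla w)$, where $B$ is measurable and symmetric with $c\le B\le C$. The difference $w=u-v$ of two solutions is a linear solution. Indeed, with $p=\nabla w$ and $q=a(\nabla u)-a(\nabla v)$, the matrix
$$B=I-\frac{p\otimes p}{|p|^2}+\frac{q\otimes q}{p\cdot q}\qquad(B=I\text{ where }p=0)$$
is uniformly elliptic and satisfies $Bp=q$.

We use the De Giorgi–Nash–Moser theory [21], in particular in the following forms.

**(P1) Harnack chains.** Let $w\ge0$ be a linear solution. Consider two points with $r/N\le\delta\le Nr$, whose $z$-coordinates are at distance at most $Nr$, and suppose the second is later by at least $r^2/N$. Then the value of $w$ at the first is at most $C_N$ times its value at the second. Here $w$ is only needed within distance $r/N$ of the path along which $z$ and $\delta$ vary linearly.

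**(P2) Boundary decay.** There is $\alpha>0$ such that every non-negative linear subsolution in $T(z,r)$ vanishing on $\Gamma$ satisfies
$$\sup_{T(z,\theta r)}w\le C\theta^\alpha\sup_{T(z,r)}w,\qquad 0<\theta<1.$$

**(P3) Initial decay.** Let $w\ge0$ be a linear subsolution in $\{|X-X_0|<K\rho\}\times(t_0,t_0+20\rho^2)$ that vanishes at $t=t_0$. Then $w(X_0,\cdot)\le Ce^{-cK}\sup w$. This follows by iterating Hölder continuity at the initial time.

**(P4) Interior regularity.** Difference quotients of a solution $u$, in space and in time, are linear solutions. Hence $\nabla u$ and $u_t$ are locally Hölder continuous. If $u$ is a solution in a cylinder of radius $2r$, then in the concentric cylinder of radius $r$,
$$r|\nabla u|+r^2|u_t|+r^2\big(\operatorname{avg}|\nabla^2u|^2\big)^{1/2}+r^3\big(\operatorname{avg}|\nabla u_t|^2\big)^{1/2}\le C\sup|u| .$$

By (P2) and (P4), bounded families of solutions vanishing on $\Gamma$ are locally precompact, even if $a$ and $\phi$ vary within (A1)–(A2). We also have
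$$\mu_u(Q(z,r))\le Cr^n\sup_{T(z,2r)}u,\qquad\qquad 0\le v\le u\ \Longrightarrow\ \mu_v\le\mu_u .\tag{2.2}$$
The first bound follows from (2.1) and Caccioppoli's inequality. The second holds because $\mu_u-\mu_v$ is the boundary flux of the non-negative linear solution $u-v$.

## 3. Reference solutions

### 3.1. Comparison at the boundary

The first lemma is a version of the almost positivity principle of De Silva and Savin [10].

**Lemma 3.1 (Boundary comparison).** *There is $\eta\in(0,\frac18)$ with the following property. Let $w\ge-1$ be a linear solution in $T(z,r)$ that vanishes on $\Gamma$, and suppose $w\ge1$ where $\eta r\le\delta\le2\eta r$. Then $w\ge0$ at all points over $Q(z,r/2)$ with $\delta\le2\eta r$.*

*Proof.* Take $z=0$ and $r=1$. Put $\eta_j=2^{-j}\eta$, $r_0=1$ and $r_{j+1}=r_j-2\sqrt{\eta_j}$. For small $\eta$, all $r_j$ exceed $\frac12$. We show by induction that, over $Q(0,r_j)$,
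$$w\ge\kappa^j\ \text{ if }\eta_j\le\delta\le2\eta_j,\qquad w\ge-\kappa^j\ \text{ if }\delta\le2\eta_j,$$
for a constant $\kappa>0$ fixed below.

Assume this for $j$. The negative part of $w$ on $\{\delta\le\eta_j\}$, extended upward by zero, is a subsolution. By (P2), its supremum is halved each time the radius of the cube decreases by $C\eta_j$. Thus $w\ge-\epsilon\kappa^j$ over $Q(0,r_j-\sqrt{\eta_j})$ for $\delta\le2\eta_j$, where $\epsilon\to0$ as $\eta\to0$.

Apply (P1) to $w+\epsilon\kappa^j$, starting from earlier points with $\delta=\eta_j$. This gives $w\ge(c_0-\epsilon)\kappa^j$ over $Q(0,r_{j+1})$ for $\eta_{j+1}\le\delta\le\eta_j$. Choose $\kappa=c_0/2$, and then $\eta$ so small that $\epsilon\le\kappa$. ∎

**Lemma 3.2 (Flat boundary).** *Let $\phi$ be an affine function of $x$ on $Q(0,1)$, and let $v$ be a solution in $T(0,1)$ vanishing on $\Gamma$.*

1. *If $v\ge0$, and $v\ge m>0$ where $\eta\le\delta\le2\eta$, then $v\ge m\delta/2$ in $T(0,\eta)$.*
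2. *If $|v|\le1$, there is $b\in\mathbb R$ such that $|v-b\delta|\le C\theta^{1+\gamma}$ in $T(0,\theta)$ for $0<\theta<\eta$. Here $\gamma=\gamma(n,\Lambda,L)>0$.*

*Proof.* Every multiple of $\delta$ is a solution. Lemma 3.1 therefore gives the first claim. It also gives $|v|\le2\delta/\eta$ in $T(0,\eta)$ when $|v|\le1$.

We continue by Krylov's argument [18]. Suppose $b_1\delta\le v\le b_2\delta$ in $T(0,r)$. At the point with $z=(0,-r^2/2)$ and $\delta=r/2$, one of the functions $v-b_1\delta$ and $b_2\delta-v$ is at least $(b_2-b_1)r/4$. By (P1) and the first claim, that function is at least $c(b_2-b_1)\delta$ in $T(0,\eta r/2)$. The oscillation of $v/\delta$ thus decays geometrically. ∎

### 3.2. Construction and properties

Since the equation is not homogeneous, we need a substitute for the Green function at every amplitude.

**Proposition 3.3 (Existence of reference solutions).** *There is $C_0$ such that, for any prescribed positive value at any prescribed point of $\Omega$, some positive solution $U$ in $\Omega$ takes that value, vanishes on $\Gamma$, is non-decreasing in $y$, and satisfies*
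$$\sup_{T(z,2r)}U\le C_0\inf_{z'\in Q(z,2r)}U(z',\phi(z')+r)\qquad\text{for all }z,r.\tag{3.1}$$

We call any $U$ with these properties a *reference solution*.

*Proof.* We first solve in the slab $\{0<\delta<R\}$, with value $0$ at the bottom and $m>0$ at the top. For smooth $\phi$, the substitution $y\mapsto y-\phi$ flattens the slab and gives a monotone equation with bounded drift. We solve it in bounded cylinders with data $m\delta/R$ [22] and exhaust the slab. For general $\phi$, we mollify and use compactness. This gives a solution with $0\le U\le m$.

A bounded linear solution $w$ that is non-positive on both sides of a slab is non-positive inside. Indeed, (P2), applied at a large scale to $w_+$ extended by zero, gives $\sup w_+\le\frac12\sup w_+$. It follows that $U$ is non-decreasing in $y$ and depends continuously on $m$. Using (P2) at the top and then (P1), we also get $U\ge c_Km$ where $R/K\le\delta\le R/2$.

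We prove (3.1) for $r\le R/8$ by the method of Fabes, Safonov and Yuan [11]. Fix $z=(x,t)$. Let $S(\rho)=\sup_{T(z,2\rho)}U$, and let $A_\rho$ be the point over $(x,t-9\rho^2)$ with $\delta=\rho$. By (P1), $U(A_{2\rho})\le2^\nu U(A_\rho)$ for some $\nu>0$. Among the numbers $\rho=2^jr\le R/4$, $j\ge0$, choose one that maximizes $\rho^{-\nu}S(\rho)$. We claim that
$$S(\rho)\le CU(A_\rho).$$

Let $K$ be a large power of $2$. If $K\rho>R/4$, then $S(\rho)\le m\le C_KU(A_\rho)$. Otherwise $S(K\rho)\le K^\nu S(\rho)$. Let $m_0$ be the supremum of $U$ over the slice of $T(z,2K\rho)$ at time $t-16\rho^2$. Monotonicity in $y$ and (P1) give $m_0\le C_KU(A_\rho)$. Applying (P3) to $(U-m_0)_+$, extended by zero below $\Gamma$, we find
$$S(\rho)\le m_0+Ce^{-cK}K^\nu S(\rho).$$
The claim follows once $K$ is fixed large enough. Consequently,
$$S(r)\le(r/\rho)^\nu S(\rho)\le CU(A_r),$$
and one more use of (P1) gives (3.1).

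Finally, choose $m$ so that $U$ takes the prescribed value, and let $R\to\infty$. Estimate (3.1) provides the required local bounds. ∎

For a reference solution $U$, we write $\mu=\mu_U$ and
$$\lambda(z,r)=U(z,\phi(z)+r)/r .$$

**Lemma 3.4 (Properties of reference solutions).**

1. *If $\|z-z'\|\le Nr$ and $1/N\le r'/r\le N$, then $\lambda(z',r')\approx_N\lambda(z,r)$. Moreover, $U(z,\phi(z)+\theta r)\le C\theta^\alpha U(z,\phi(z)+r)$ for $\theta<1$.*
2. *We have $U_y\approx|\nabla U|\approx U/\delta$.*
3. *We have $\mu(Q(z,r))\approx\lambda(z,r)|Q(z,r)|$. In particular, $\mu$ is doubling.*

*Proof.* Part 1 follows from (3.1) and (P2).

The upper bound in part 2 follows from (P4). For the lower bound at height $\delta=r$, consider the vertical line over $z-(0,r^2)$. By part 1, $U$ increases along it by at least $cr\lambda(z,r)$ between the heights $\theta r$ and $r$, for a fixed small $\theta$. So $U_y\ge c\lambda(z,r)$ at some point of this segment. Now apply (P1) to the non-negative difference quotients in $y$.

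The upper bound in part 3 is (2.2). For the lower bound, normalize $r=\lambda(z,r)=1$. Take a cylinder $\mathcal C$ of fixed small radius, centered at $(z,\phi(z))$, with $\mathcal C\cap\Omega\subset T(z,1)$. Let $B$ be the matrix associated with $U$, extended by $I$ below $\Gamma$. Let $v$ solve the linear equation in $\mathcal C$ with $v=U$ on the parabolic boundary.

Then $v\ge U$, and Harnack's inequality gives $v\ge c_1$ near the center. By (P2), $U\le c_1/2$ in a fixed smaller neighborhood of the center. Hence $\iint_{\mathcal C}(v-U)\ge c$. On the other hand, $v-U$ solves the linear equation with the boundary flux as source and with zero data. Testing with the bounded solution of the backward problem with right-hand side $1$ gives $\iint_{\mathcal C}(v-U)\le C\mu(Q(z,1))$. ∎

## 4. The hodograph formulation

### 4.1. Reduction to a half-space

Let $U$ be a reference solution. By Lemma 3.4, the relation $U(z,h(z,s))=s$ defines a $C^1$ function $h$ on $\mathbb R^n\times(0,\infty)$ with $h(z,0^+)=\phi(z)$. For functions of $(z,s)$, the operators $\nabla$ and $\operatorname{div}$ act on $(x,s)$.

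For $\zeta=(\zeta',\zeta_n)$ with $\zeta_n>0$, put
$$p(\zeta)=\frac{(-\zeta',1)}{\zeta_n},\qquad \mathcal H(\zeta)=-\zeta_n\big(a'(p),\ a(p)\cdot p\big),\quad p=p(\zeta).$$
Here $a'$ consists of the first $n-1$ components of $a$. We have $\nabla U=p(\nabla h)$ and $U_t=-h_t/h_s$. Testing the equation for $U$ with $\psi(z,U)$ and substituting $dy=h_s\,ds$, we obtain
$$h_t=\operatorname{div}\mathcal H(\nabla h).\tag{4.1}$$

**Lemma 4.1 (Monotonicity of the transformed law).** *Let $\mathcal K=\{|\zeta|\le N,\ \zeta_n\ge1/N\}$. The restriction of $\mathcal H$ to $\mathcal K$ has a strongly monotone Lipschitz extension $H:\mathbb R^n\to\mathbb R^n$, with constants depending only on $N$ and $\Lambda$.*

*Proof.* Let $p=p(\zeta)$ and $\bar p=p(\bar\zeta)$. The vectors $\zeta_np$ and $\bar\zeta_n\bar p$ both have last component $1$. Therefore
$$\mathcal H(\zeta)\cdot(\zeta-\bar\zeta)=\zeta_n\,a(p)\cdot\big(\zeta_np-\bar\zeta_n\bar p-(\zeta_n-\bar\zeta_n)p\big)=\zeta_n\bar\zeta_n\,a(p)\cdot(p-\bar p).$$
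Adding the identity with the two points exchanged gives
$$\big(\mathcal H(\zeta)-\mathcal H(\bar\zeta)\big)\cdot(\zeta-\bar\zeta)=\zeta_n\bar\zeta_n\big(a(p)-a(\bar p)\big)\cdot(p-\bar p).$$
The map $\zeta\mapsto p$ is bi-Lipschitz on $\mathcal K$, so $\mathcal H$ is strongly monotone and Lipschitz there.

For small $\tau>0$, the map $\mathrm{id}-\tau\mathcal H$ is then a strict contraction on $\mathcal K$. By Kirszbraun's theorem it extends to a map $\mathcal N$ on $\mathbb R^n$ with the same Lipschitz constant. Take $H=(\mathrm{id}-\mathcal N)/\tau$. ∎

### 4.2. The interface estimate

For $\xi\in\mathbb R^n$, let $\Delta_\xi F(z,s)=F(z+\xi,s)-F(z,s)$, and set
$$[F]^2=\int_{\mathbb R^n}\|\Delta_\xi F\|_{L^2}^2\,\frac{d\xi}{\|\xi\|^{n+2}} .$$

**Lemma 4.2 (Neumann data control the trace).** *Let $H$ be strongly monotone and Lipschitz with $H(0)=0$. Let $g\in H^1(\mathbb R^n\times\mathbb R_+)$, $k\in L^2(\mathbb R^n)$ and $F\in L^2$ satisfy*
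$$\iint\big(g_t\psi+H(\nabla g)\cdot\nabla\psi\big)=\int k\,\psi(\cdot,0)+\iint F\cdot\nabla\psi\qquad\text{for all }\psi\in H^1.\tag{4.2}$$
*Then the $\beta$-numbers of $g^0=g(\cdot,0)$ satisfy*
$$\int_{\mathbb R^n}\int_0^\infty\beta_{g^0}(z,r)^2\,\frac{dr}r\,dz\le C\big(\|k\|_{L^2}^2+[F]^2\big),$$
*where $C$ depends on $n$ and on the constants of $H$.*

*Proof.* Let $\omega=(\omega_x,\omega_t)$ be the Fourier variable dual to $z$, and put $\langle\omega\rangle^2=|\omega_x|^2+|\omega_t|$. Define
$$\mathcal E(f)^2=\|\nabla f\|_{L^2}^2+\big\||\omega_t|^{1/2}\hat f\big\|_{L^2}^2 .$$
Integrating $\partial_s|\hat f|^2$ in $s$ gives the trace inequality $\|\langle\omega\rangle^{1/2}\hat f(\cdot,0)\|_{L^2}\le C\mathcal E(f)$.

Let $f=\Delta_\xi g$, and let $\mathsf T$ be the Fourier multiplier $i\operatorname{sgn}\omega_t$. Subtract (4.2) from its translate and test with $f+\kappa\mathsf Tf$. The time derivative contributes $\kappa\||\omega_t|^{1/2}\hat f\|^2$. The term containing $H$ contributes at least $(c-C\kappa)\|\nabla f\|^2$. For a fixed small $\kappa$, the trace inequality yields
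$$\int\langle\omega\rangle\,|\widehat{\Delta_\xi g^0}|^2\le C\mathcal E(f)^2\le C\int\langle\omega\rangle^{-1}|\widehat{\Delta_\xi k}|^2+C\|\Delta_\xi F\|_{L^2}^2 .$$
By parabolic homogeneity, $\int|e^{i\xi\cdot\omega}-1|^2\|\xi\|^{-n-2}d\xi\approx\langle\omega\rangle$. Integration in $\xi$ therefore gives
$$\int\langle\omega\rangle^2|\widehat{g^0}|^2\le C\big(\|k\|^2+[F]^2\big).$$

To estimate $\beta_{g^0}(z,r)$, use as $\ell$ the first-order Taylor polynomial in $x$ of $\Phi_r*g^0$ at $z$. For $\xi\in Q(0,r)$, the difference $g^0-\ell$ at $z+\xi$ is given by the multiplier
$$e^{i\xi\cdot\omega}-\widehat{\Phi_r}(\omega)(1+i\xi_x\cdot\omega_x).$$
Since $\Phi$ is even, its modulus is at most $C\min(1,r^2\langle\omega\rangle^2)$. We conclude by Plancherel's theorem and the identity $\int_0^\infty\min(1,r^4\langle\omega\rangle^4)\,r^{-3}dr=\langle\omega\rangle^2$. ∎

## 5. Analysis of the boundary for a given flux

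For a non-empty closed set $E\subset\mathbb R^n$, let $d_E$ be the parabolic distance to $E$, and let $\epsilon\in[0,1]$. A Whitney partition of unity adapted to $d_E+\epsilon$ gives functions $\varrho$ and $\tilde\phi$, smooth where $d_E+\epsilon>0$, such that
$$\varrho\approx d_E+\epsilon,\qquad|\tilde\phi-\phi|\le C\varrho,\qquad|\partial_x^\nu\partial_t^j\varrho|+|\partial_x^\nu\partial_t^j\tilde\phi|\le C_{\nu,j}\,\varrho^{1-|\nu|-2j}\quad(|\nu|+j\ge1).\tag{5.1}$$

**Theorem 5.1 (The flux controls the boundary).** *Let $U$ be a reference solution and let $E\subset\overline{Q(0,1)}$ be compact. Suppose that $M^{-1}\le\lambda(z,r)\le M$ for all $z\in E$ and $0<r\le1$. Then*
$$\int_E\int_0^1\beta(z,r)^2\,\frac{dr}r\,dz\le C(M).$$

*Proof.* In this proof constants may depend on $M$, but not on $\epsilon$. Assume $E\neq\emptyset$ and $\phi(0)=0$, and fix $\epsilon\in(0,1)$.

*Step 1: the non-degenerate region.* Let
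$$\mathcal S=\{(z,s):\|z\|\le6,\ \varrho(z)/2\le s\le3\}.$$
By Lemma 3.4(1), we have $\lambda(z,s)\approx1$ and hence $h-\phi\approx s$ on $\mathcal S$. By Lemma 3.4(2) and (P4), on $\mathcal S$ the gradient $\nabla h$ stays in a fixed set $\mathcal K$ as in Lemma 4.1, and $|h_t|\le C/s$. Moreover,
$$\operatorname{avg}\big(s^2|\nabla^2h|^2+s^4|\nabla h_t|^2\big)\le C\tag{5.2}$$
on the parabolic box of size $cs$ around any point of $\mathcal S$.

Let $H$ be the extension from Lemma 4.1. Subtracting the same constant vector from $H$ and $\mathcal H$, we may assume $H(0)=0$.

*Step 2: filling in the rest of the half-space.* Let $\chi_0$ be smooth, equal to $0$ on $[0,1]$ and to $1$ on $[2,\infty)$. Put $\chi=\chi_0(s/\varrho)$. Let $\vartheta$ be a smooth cutoff supported in $\{\|z\|<5,\ s<2\}$ and equal to $1$ on $\{\|z\|\le4,\ s\le1\}$. Define
$$g_1=\chi h+(1-\chi)\tilde\phi,\qquad g=\vartheta g_1,\qquad J=\vartheta\chi\,\mathcal H(\nabla h).$$
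The function $g$ is Lipschitz with compact support, and $J$ vanishes near $s=0$. By (4.1), $g_t-\operatorname{div}J=G_1+G_2$, where
$$G_1=\vartheta\big(\chi_t(h-\tilde\phi)+(1-\chi)\tilde\phi_t-\nabla\chi\cdot\mathcal H(\nabla h)\big),\qquad G_2=\vartheta_tg_1-\chi\nabla\vartheta\cdot\mathcal H(\nabla h).$$
Integrating by parts in $s$, we see that (4.2) holds with
$$k=\int_0^\infty(G_1+G_2)\,ds,\qquad F=F_0+e_n\int_s^\infty(G_1+G_2)\,ds',\qquad F_0=H(\nabla g)-J .$$

*Step 3: estimates of the data.* Put $\sigma=\varrho+s$. By (5.1) and Step 1, each of the functions $f=F_0,\ \varrho G_1,\ G_2$ satisfies
$$|f|\le C,\qquad\operatorname{avg}\big(\sigma^2|\nabla_xf|^2+\sigma^4|f_t|^2\big)\le C\quad\text{on boxes of size }c\sigma .\tag{5.3}$$
All three vanish outside $\operatorname{supp}\vartheta$. The function $G_1$ is supported in $\{s\le2\varrho\}$. The function $G_2$ is supported where $\vartheta$ is not locally equal to $1$, and there $\sigma\approx1$. The function $F_0$ is supported in the union of these two sets. In particular, $k$ is bounded with bounded support, so $\|k\|_{L^2}\le C$.

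For $w=\varrho$ or $w=1$, say that $f$ is *of type $w$* if it is bounded by $C$, supported in $\{\|z\|\le5,\ s\le Cw(z)\}$, and satisfies
$$\int_{Q(z,cw(z))}\int_0^\infty\big(w^2|\nabla_xf|^2+w^4|f_t|^2\big)\,ds\,dz'\le Cw(z)^{n+2}\qquad\text{for all }z .$$
By (5.3) and the Cauchy–Schwarz inequality, $\int_s^\infty G_1$ is of type $\varrho$ and $\int_s^\infty G_2$ is of type $1$. The cutoff $\chi_0(s/2\varrho)$ splits $F_0$ into one term of each type.

If $f$ is of type $w$, then
$$\|\Delta_\xi f\|_{L^2}^2\le C\int_{Q(0,C)}w\,\min\big(1,\|\xi\|/w\big)^2\,dz .\tag{5.4}$$
Indeed, where $w(z)\le C_1\|\xi\|$ we also have $w(z+\xi)\le C\|\xi\|$. There we estimate the two terms of $\Delta_\xi f$ separately, using $\int|f|^2ds\le Cw$. Where $w(z)>C_1\|\xi\|$, with $C_1$ large, the segment from $z$ to $z+\xi$ lies in a cube on which $w$ is comparable to a constant. There we integrate the derivative along the segment and sum over a Whitney family of cubes.

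Since $\int_0^\infty w\min(1,r/w)^2r^{-2}dr=2$, estimate (5.4) gives $[F]\le C$.

*Step 4: conclusion.* Lemma 4.2 bounds the square function of $g^0$, which equals $\tilde\phi$ on $Q(0,4)$. For $z\in E$ and $r\le1$, (5.1) gives
$$\beta(z,r)^2\le2\beta_{g^0}(z,r)^2+Cr^{-2}\epsilon^2+Cr^{-2}\operatorname{avg}_{Q(z,r)}d_E^2 .$$
Integrate over $E\times(\epsilon,1)$ with respect to $dz\,dr/r$. The first two terms contribute at most $C$. By Fubini's theorem, the third contributes at most
$$C\int_{Q(0,2)\setminus E}d_E(z')^2\int_{d_E(z')}^\infty\frac{dr}{r^3}\,dz'\le C .$$
Let $\epsilon\to0$. ∎

## 6. Analysis of the flux for a given boundary

The analysis has two steps. We first show that a reference solution is close to a multiple of a smoothed distance function. We then convert this into a lower bound for the flux.

### 6.1. Decay of the excess

Let $\phi^\rho=\Phi_\rho*\phi$, and fix $\kappa\in(0,1]$ with $\kappa|\partial_\rho\phi^\rho|\le\frac12$. As in the Dahlberg–Kenig–Nečas–Stein change of variables (see [13]), the relation
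$$y=D+\phi^{\kappa D}(z)$$
defines a smooth function $D$ on $\Omega$ with $\frac23\delta\le D\le2\delta$. We set
$$\bar\beta(z,r)^2=\frac1r\int_0^{8r}\operatorname{avg}_{z'\in Q(z,r)}\beta(z',\rho)^2\,d\rho .$$

**Lemma 6.1 (Affine approximation).** *For each $z_0$ and $r$ there is an affine function $\ell(x)$ with $|\nabla\ell|\le C$ such that $l=y-\ell(x)$ satisfies*
$$\operatorname{avg}_{Q(z_0,r)}\frac{|\phi-\ell|^2}{r^2}+\operatorname{avg}_{T(z_0,r)}\Big(\frac{|D-l|^2}{r^2}+|\nabla(D-l)|^2+\delta^2D_t^2\Big)\le C\bar\beta(z_0,r)^2 .$$

*Proof.* Let $\ell$ attain $\beta_0=\beta(z_0,4r)$. Then $|\nabla\ell|\le C$ and $\beta_0\le C\bar\beta(z_0,r)$. Convolution with $\Phi_\rho$ reproduces affine functions of $x$. Hence
$$|\partial_\rho\phi^\rho|+\rho|\partial_t\phi^\rho|+\rho|\partial_\rho\nabla_x\phi^\rho|\le C\beta(z,\rho).$$
For $z\in Q(z_0,r)$ and $\rho\le2r$, it follows that
$$|\phi^\rho-\ell|\le Cr\beta_0+C\int_0^{2r}\beta(z,\rho')\,d\rho',\qquad|\nabla_x\phi^\rho-\nabla\ell|\le C\beta_0+C\int_\rho^{2r}\beta(z,\rho')\,\frac{d\rho'}{\rho'} .$$
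With $\rho=\kappa D$, we have $D-l=\ell-\phi^\rho$ and
$$(\nabla D,\ D_t)=\frac{(-\nabla_x\phi^\rho,\ 1,\ -\partial_t\phi^\rho)}{1+\kappa\,\partial_\rho\phi^\rho}.$$
Change variables from $y$ to $\rho$, and apply Hardy's inequality
$$\int_0^{2r}\Big(\int_\rho^{2r}\beta\,\frac{d\rho'}{\rho'}\Big)^2d\rho\le4\int_0^{2r}\beta^2\,d\rho .\qquad∎$$

For a reference solution $U$, define the *excess*
$$e(z,r)=\frac1{r\lambda(z,r)}\min_{b\in\mathbb R}\Big(\operatorname{avg}_{T(z,r)}|U-bD|^2\Big)^{1/2}.$$
By (3.1), $e\le C$, and the minimizer satisfies $0<b\le C\lambda(z,r)$.

**Lemma 6.2 (Energy estimate).** *With the minimizing $b$, the function $Z=U-bD$ satisfies*
$$\operatorname{avg}_{T(z,r/2)}\big(|\nabla Z|^2+Z^2/\delta^2\big)\le C\lambda(z,r)^2\big(e(z,r)+\bar\beta(z,r)\big)^2 .$$

*Proof.* Normalize $r=\lambda(z,r)=1$. Since $\nabla l$ is constant,
$$Z_t-\operatorname{div}q=-bD_t,\qquad q=a(\nabla U)-a(b\nabla l).$$
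By (A1),
$$|q|\le C|\nabla Z|+C|\nabla(D-l)|,\qquad q\cdot\nabla Z\ge c|\nabla Z|^2-C|\nabla(D-l)|^2 .$$
Let $\chi$ be a smooth cutoff equal to $1$ on $T(z,\frac12)$ and vanishing near $\partial T(z,1)\cap\overline\Omega$, except along its bottom. Test with $\chi^2Z^\epsilon$, where $Z^\epsilon=(|Z|-\epsilon)_+\operatorname{sgn}Z$. This function has compact support in $\Omega$, since $Z$ vanishes on $\Gamma$.

Hardy's inequality on vertical lines gives $\|\chi Z^\epsilon/\delta\|_{L^2}\le2\|\partial_y(\chi Z^\epsilon)\|_{L^2}$. The source term is thus bounded by $C\|\delta D_t\|_{L^2}\|\nabla(\chi Z^\epsilon)\|_{L^2}$. Absorb the gradient terms, use Lemma 6.1, and let $\epsilon\to0$. ∎

**Lemma 6.3 (Contraction of the excess).** *There are $\theta\in(0,1)$ and $C$ such that, for all reference solutions and all $z,r$,*
$$e(z,\theta r)\le\tfrac12e(z,r)+C\bar\beta(z,r).$$

*Proof.* Fix $\theta<\eta/4$, to be chosen below, and suppose that no constant $C$ works. After normalization, there are $a_j,\phi_j,U_j$ with $\phi_j(0)=0$, $\lambda_j(0,1)=1$ and
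$$e_j(0,\theta)>\tfrac12e_j+j\bar\beta_j,\qquad\text{where }e_j=e_j(0,1),\ \ \bar\beta_j=\bar\beta_j(0,1).$$
Since $e_j(0,\theta)\le C_\theta e_j$, we have $e_j>0$ and $\bar\beta_j/e_j\to0$. In particular, $\bar\beta_j\to0$.

Along a subsequence, $a_j$, $\phi_j$, $U_j$ and the affine functions $l_j$ of Lemma 6.1 converge. The limit boundary over $Q(0,1)$ is the hyperplane $\{l=0\}$, where $l=\lim l_j$. Apply Lemma 3.2(1) to the limit of $U_j$. It shows that, for large $j$,
$$\lambda_j(0,\theta)\ge c,\qquad\text{with }c\text{ independent of }\theta.\tag{6.1}$$

Let $Z_j=U_j-b_jD_j$ be as in Lemma 6.2, and put $v_j=(U_j-b_jl_j)/e_j$. By Remark 2.1, $v_j$ is a solution for a law satisfying (A1). By Lemma 6.1, $v_j-Z_j/e_j$ and its gradient tend to zero in $L^2(T_j(0,1))$. So $v_j$ is bounded in $L^2$. By local boundedness and (P4), a subsequence converges in the interior, together with its gradients, to a solution $v$ for a law satisfying (A1).

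Lemma 6.2 and Fatou's lemma give
$$\int_{T(0,1/2)}\big(|\nabla v|^2+v^2/l^2\big)\le C .$$
Thus $v$ has zero trace on $\{l=0\}$. By the linear theory, it vanishes there continuously and satisfies $|v|\le C$ in $T(0,\frac14)$. Lemma 3.2(2) provides $b_*$ such that $|v-b_*l|\le C\theta^{1+\gamma}$ in $T(0,\theta)$.

By Lemma 6.2, the integral of $(Z_j/e_j)^2$ over $T_j(0,\frac12)\cap\{\delta_j<\tau\}$ is at most $C\tau^2$. Hence $Z_j/e_j\to v$ in $L^2$ up to the boundary. Also $D_j\to l$ in $L^2$. Using the competitor $b_j+b_*e_j$ together with (6.1), we obtain
$$\limsup_{j\to\infty}\frac{e_j(0,\theta)}{e_j}\le C\theta^\gamma ,$$
with $C$ independent of $\theta$. This is a contradiction once $C\theta^\gamma<\frac12$. ∎

### 6.2. Lower bound for the flux

**Lemma 6.4 (Oscillation of the flux).** *If $\psi\in C_c^\infty(Q(0,\frac12))$ has mean zero, then*
$$|\psi_r*\mu(z)|\le C_\psi\,\lambda(z,r)\big(e(z,r)+\bar\beta(z,r)\big).$$

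*Proof.* Normalize $z=0$ and $r=\lambda(0,1)=1$. If $\bar\beta$ exceeds a fixed small constant, the claim follows from Lemma 3.4(3). Otherwise, $\phi-\ell$ is Lipschitz in the parabolic metric and small in $L^2$, so $|\phi-\ell|\le\frac18$ on $Q(0,\frac12)$.

Take $\Psi=\psi(-z)\chi_1(l)$, where $\chi_1\in C_c^\infty(-\frac14,\frac14)$ equals $1$ on $[-\frac18,\frac18]$. With this test function, the right-hand side of (2.1) is $\psi*\mu(0)$.

The function $V=b\max(l,0)$ is a solution above $\{l=0\}$ whose boundary flux is a constant multiple of $dz$. That flux annihilates $\psi$. Subtracting the two identities, with $U$ extended by zero, gives
$$|\psi*\mu(0)|\le C_\psi\iint_{\operatorname{supp}\Psi}\big(|U-V|+|\nabla U-\nabla V|\big).$$
In $\Omega$ we have $U-bl=Z+b(D-l)$, which is controlled by Lemmas 6.1 and 6.2. Over $Q(0,1)$, the symmetric difference of $\Omega$ and $\{l>0\}$ has measure $\int|\phi-\ell|\le C\bar\beta$. The claim follows. ∎

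**Theorem 6.5 (The boundary controls the flux).** *Let $U$ be a reference solution with $\lambda(0,1)=1$. Let $E\subset\overline{Q(0,1)}$ be compact with $|E|>0$, and suppose that $\int_0^1\beta(z,r)^2\,dr/r\le M$ for every $z\in E$. Then*
$$\mu(E)\ge|E|\exp\big(-C(1+M)/|E|\big).$$

*Proof.* Take $\varrho$ from (5.1) with $\epsilon=0$, so that $C_1^{-1}d_E\le\varrho\le C_1d_E$. Put $N=2C_1^2$ and
$$\Sigma=\{(z,r):0<r\le1,\ d_E(z)\le Nr\}.$$

*Step 1: a square function estimate.* Using $\beta\le L$ and comparing with a nearest point of $E$, we get
$$\int_0^8\frac{\beta(z',\rho)^2}{\rho+d_E(z')}\,d\rho\le C(1+M)\qquad\text{for every }z'.$$
If $(z,r)\in\Sigma$, $z'\in Q(z,r)$ and $\rho\le8r$, then $r\ge c(\rho+d_E(z'))$. Fubini's theorem therefore gives $\iint_\Sigma\bar\beta^2\,dz\,dr/r\le C(1+M)$.

By Lemma 6.3 and the bound $e\le C$, for every $z$ and $r_0\in(0,1)$,
$$\int_{r_0}^1e^2\,\frac{dr}r\le C+\frac12\int_{r_0}^1e^2\,\frac{dr}r+C\int_{r_0}^1\bar\beta^2\,\frac{dr}r .$$
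Absorbing the second term and integrating in $z$, we conclude that
$$\iint_\Sigma(e+\bar\beta)^2\,\frac{dz\,dr}r\le C(1+M).\tag{6.2}$$

*Step 2: evolution of the logarithm.* Let $m(z,r)=\Phi_r*\mu(z)$. By Lemma 3.4, $m\approx\lambda$. Put $\mathcal D_j=r\partial_{x_j}$ and $\psi^j=x_j\Phi$ for $j<n$, and put $\mathcal D_n=r^2\partial_t$ and $\psi^n=2t\Phi$. Then $r\partial_r\Phi_r=-\sum_j\mathcal D_j\psi^j_r$. With $q_j=(\psi_r^j*\mu)/m$, this gives
$$r\partial_r\log m=-\sum_j\mathcal D_jq_j-\sum_jq_j\,\frac{\mathcal D_jm}m .\tag{6.3}$$
The kernels $\psi^j$ and the derivatives of $\Phi$ have mean zero. Lemma 6.4 thus yields
$$|q_j|+|\mathcal D_jm|/m\le C(e+\bar\beta)\le C .$$

*Step 3: localization.* Let $\chi=\chi_2(\varrho/r)$, where $\chi_2$ is smooth and non-increasing, equal to $1$ on $[0,C_1]$ and to $0$ on $[2C_1,\infty)$. For $r\le1$, the function $\chi$ is supported in $\Sigma$. Its derivatives are supported in
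$$\mathcal T=\{(z,r)\in\Sigma:d_E(z)\ge r\},$$
and satisfy $0\le r\chi_r\le C$ and $|\mathcal D_j\chi|\le C$.

Let $I(r)=\int\chi\log m\,dz$. Use (6.3), integrate by parts in $z$, and note that $\chi_r\log m\le\chi_rm$. This gives
$$I(1)-I(r_0)\le C\iint_{\mathcal T}(1+m)\,\frac{dz\,dr}r+C\iint_\Sigma(e+\bar\beta)^2\,\frac{dz\,dr}r .$$
If $(z,r)\in\mathcal T$, then $d_E\approx r$ on $Q(z,r/2)$. By Fubini's theorem, the first term on the right is therefore at most $C+C\mu(Q(0,C))\le C$. Since $I(1)\ge-C$, estimate (6.2) gives $I(r_0)\ge-C(1+M)$ for all $r_0\in(0,1)$.

Finally, $\int\chi(z,r_0)\,dz\ge|E|$. Jensen's inequality then yields
$$\mu(\{d_E\le Cr_0\})\ge\int\chi(z,r_0)\,m(z,r_0)\,dz\ge|E|\exp\big(-C(1+M)/|E|\big).$$
Let $r_0\to0$. ∎

## 7. Characterization of the boundary flux

We can now prove the two main results.

**Theorem 7.1 (Pointwise criterion).** *Assume (A1)–(A2). Let $u>0$ be a solution in $T(z_0,r_0)$ that vanishes on $\Gamma$. Then, for almost every $z\in Q(z_0,r_0)$,*
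$$k_u(z)>0\quad\iff\quad\int_0^1\beta(z,r)^2\,\frac{dr}r<\infty .$$

*Proof.* The statement is local. On a box $T(z,r)$ whose closure lies in $T(z_0,r_0)\cup\Gamma$, the function $u$ is bounded, and it is bounded away from zero where $\eta r\le\delta\le2\eta r$. By Proposition 3.3 and Lemma 3.1, there are reference solutions with $U_1\le u\le U_2$ near $(z,\phi(z))$. In view of (2.2), it suffices to treat a reference solution $U$.

For almost every $z$, the quotient $\mu(Q(z,r))/|Q(z,r)|$ tends to $k_U(z)<\infty$ as $r\to0$. If this limit is positive, Lemma 3.4(3) shows that $z$ belongs to one of the closed sets
$$\{z:M^{-1}\le\lambda(z,r)\le M\text{ for all }r\le1\},\qquad M\in\mathbb N .$$
By Theorem 5.1, the square function is finite almost everywhere on each of them.

Conversely, suppose that $k_U=0$ on a set of positive measure where the square function is finite. Remove a null set that carries the singular part of $\mu$. What remains contains a compact set $E$ with $|E|>0$ and $\mu(E)=0$, lying in a unit cube, on which the square function is bounded. This contradicts Theorem 6.5. ∎

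We write $\mu\in A_\infty$ if $\mu=k\,dz$ and, for some $q>1$ and $C$,
$$\big(\operatorname{avg}_Qk^q\big)^{1/q}\le C\operatorname{avg}_Qk\qquad\text{for all cubes }Q .$$
We recall three standard facts, which hold for parabolic cubes with the same proofs.

* A doubling measure belongs to $A_\infty$ if $\mu(F)\ge c\mu(Q)$ whenever $F\subset Q$ and $|F|\ge\frac12|Q|$ [6].
* If $\mu\in A_\infty$, then $|F|/|Q|\le C(\mu(F)/\mu(Q))^\tau$ for some $\tau>0$ and all $F\subset Q$ [6].
* Let $b_I\ge0$ be indexed by dyadic cubes. Suppose that each $I_0$ has a subset of measure at least $\frac14|I_0|$ on which $\sum_{z\in I\subset I_0}b_I\le N$. Then $\sum_{I\subset I_0}b_I|I|\le C(N)|I_0|$ for all $I_0$ [9, Part IV, Lemma 1.12].

**Theorem 7.2 (Non-linear Lewis–Murray theorem and converse).** *Assume (A1)–(A2). The following statements are equivalent.*

1. *The function $\phi$ is regular.*
2. *There are $q>1$ and $C_*$ such that, for all $z,r$ and every bounded solution $u\ge0$ in $T(z,2r)$ vanishing on $\Gamma$, the flux $\mu_u$ is absolutely continuous on $Q(z,r)$ and*
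$$\big(\operatorname{avg}_{Q(z,r)}k_u^q\big)^{1/q}\le\frac{C_*}r\sup_{T(z,2r)}u .$$
3. *The flux of some reference solution belongs to $A_\infty$.*

*The constants in each statement depend only on $n,\Lambda,L$ and on the constants in any one of the others.*

*Proof.* $(1)\Rightarrow(2)$. Let $U$ be any reference solution and $Q$ any cube. Normalize so that $Q=Q(0,1)$ and $\lambda(0,1)=1$. By Chebyshev's inequality, the square function is at most a fixed $M$ outside a subset of $Q$ of measure $\frac18|Q|$.

Any $F\subset Q$ with $|F|\ge\frac12|Q|$ therefore contains a compact set $E$ as in Theorem 6.5, with $|E|\ge\frac14|Q|$. So $\mu(F)\ge c\mu(Q)$. Hence $\mu\in A_\infty$, uniformly over all reference solutions.

Now let $u$ be as in (2), with $S=\sup_{T(z,2r)}u>0$. Choose $U$ with $\lambda(z,r)=CS/r$, where $C$ is so large that $U\ge2S$ in the part of $T(z,2r)$ where $2\eta r\le\delta\le4\eta r$. Lemma 3.1, applied to $(U-u)/S$, gives $u\le U$ near $\Gamma$ over $Q(z,r)$. By (2.2), $\mu_u\le\mu$ on $Q(z,r)$. The estimate follows from Lemma 3.4(3).

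$(2)\Rightarrow(3)$. Apply (2) to a reference solution, and use (3.1) and Lemma 3.4(3).

$(3)\Rightarrow(1)$. Normalize a given cube as above. By Lemma 3.4(3) and the Vitali covering lemma, the points of $Q$ with $\lambda(z,r)>M$ for some $r\le1$ form a set of Lebesgue measure at most $C/M$. Similarly, the points with $\lambda(z,r)<1/M$ for some $r\le1$ form a set of $\mu$-measure at most $C/M$. By the $A_\infty$ property, this second set has Lebesgue measure at most $CM^{-\tau}$.

For a fixed large $M$, Theorem 5.1 thus applies to a compact set of measure at least $\frac12|Q|$. By Chebyshev's inequality, the square function is bounded by a fixed constant on a quarter of $Q$. This holds for every cube, at its own scale.

Apply the third fact above with $b_I=\beta(z_I,2r_I)^2$ for $I=Q(z_I,r_I)$. The comparison property stated after Definition 2.3 allows us to pass between the sums and the integrals in $r$. It follows that $\phi$ is regular. ∎

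## 8. Examples

### 8.1. Admissible flux laws

Assumption (A1) holds for the Carreau-type law
$$a(p)=\big(\nu_\infty+\nu_0(1+|p|^2)^{-s}\big)p,\qquad\nu_\infty,\nu_0>0,\quad0<s\le\tfrac12,$$
which is not homogeneous. It also holds for $a(p)=p+\frac12|p|\,e_1$, which is not differentiable at $0$ and, for $n\ge2$, is not a gradient. No smallness of the non-linearity is needed in our results.

### 8.2. An oscillating wall

Let
$$\phi(t)=\sum_{j\ge1}b_j2^{-j}\cos(4^jt),\qquad|b_j|\le1 .$$
This function satisfies (A2), and
$$\beta(z,r)\le C\sum_j|b_j|\min\big(2^jr,(2^jr)^{-1}\big).$$
Hence $\phi$ is regular if $\sum b_j^2<\infty$.

For a lower bound, take a Schwartz function $\psi$ on $\mathbb R$ with $\hat\psi(1)=1$ and $\operatorname{supp}\hat\psi\subset(\frac12,2)$. It has mean zero and isolates one frequency of $\phi$, so
$$\frac{|b_j|}2=2^j\Big|\int\psi(\tau)\,\phi(t-4^{-j}\tau)\,d\tau\Big|\le C\sum_{i\ge0}2^{-i}\beta(z,2^{i-j}).$$
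Squaring and summing gives $\sum b_j^2\le C+C\int_0^1\beta(z,r)^2\,dr/r$ at every $z$.

Theorems 7.1 and 7.2 now give a dichotomy, valid for every law satisfying (A1) and every positive solution vanishing on the wall. If $\sum b_j^2<\infty$, the flux and Lebesgue measure are mutually absolutely continuous. If $\sum b_j^2=\infty$, they are mutually singular.

## 9. Conclusions

We have characterized the Lip$(1,\frac12)$ graphs on which a quasilinear diffusion has a flux density, both pointwise and in scale-invariant form. The criteria do not depend on the flux law, so the conditions found for the heat equation govern the whole class of strongly monotone Lipschitz laws. The proof uses neither a Green function nor an adjoint of the non-linear equation. In the linear case it gives a different proof of the theorem of [4]. It does use translation invariance and uniform parabolicity. Laws depending on $(X,t)$, and degenerate equations such as the evolutionary $p$-Laplace equation, are not covered.
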